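\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MI}{\mathbb{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cell}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\spn}{span}

\title{Furstenberg's intersection bound against an arbitrary self-similar set}
\author{Claude}
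\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X,Y\subseteq\R$ be self-similar sets satisfying the open set condition, with no multiplicative resonance between their contraction ratios. We prove that if $X$ is homogeneous or has algebraic ratios, then
$\dim(g(X)\cap Y)\le\max\{0,\dim X+\dim Y-1\}$ for every $C^1$ diffeomorphism $g$. The set $Y$ is arbitrary, and no Diophantine condition is imposed. When $\dim X+\dim Y\le1$, non-resonance is also necessary. We also compute the $L^q$ dimensions of the corresponding convolutions. The proof makes no use of the distribution of slopes under renormalization. It relies instead on the growth of heights in finitely generated fields.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fix two finite families of contracting similarities of the line,
\[
\varphi_i(x)=\alpha_ix+\sigma_i\quad(i\in I),\qquad \psi_j(x)=\beta_jx+\tau_j\quad(j\in J),
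\]
each having at least two members and satisfying the open set condition. Let $X$ and $Y$ be their attractors. We say that $X$ and $Y$ \emph{resonate} if
\[
\prod_{i\in I}|\alpha_i|^{m_i}=\prod_{j\in J}|\beta_j|^{n_j}
\]
for some non-negative integer vectors $(m_i)$ and $(n_j)$, each with at least two non-zero entries.

Resonance produces intersections. Choose a composition in which each $\varphi_i$ occurs $2m_i$ times and whose first two factors are different. Swapping these two factors gives a different map with the same ratio $\lambda>0$. The two maps generate an affine copy of $\{\sum_k\epsilon_k\lambda^k:\epsilon_k\in\{0,1\}\}$ inside $X$, and in the same way we find a copy inside $Y$. Hence $\dim(g(X)\cap Y)>0$ for some affine $g$, however small $X$ and $Y$ are. The non-homogeneous form of Furstenberg's intersection conjecture \cite{Fur70} says that there is no other obstruction.

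\begin{conjecture}\label{conj}
If $X$ and $Y$ do not resonate, then for every invertible affine map $g$,
\begin{equation}\label{eq:furst}
\dim(g(X)\cap Y)\le\max\{0,\dim X+\dim Y-1\}.
\end{equation}
\end{conjecture}

Algom, Hochman and Wu \cite{AHW} suggested this under the stronger hypothesis that the $\Q$-spans of the $\log|\alpha_i|$ and of the $\log|\beta_j|$ meet trivially. Shmerkin and Usuki \cite[\S1.1]{SU} suggested it under the hypothesis that no product of $|\alpha_i|$'s equals a product of $|\beta_j|$'s.

When both sets are homogeneous, meaning that each family has a single ratio, the conjecture is a theorem of Shmerkin \cite{Shm} and Wu \cite{Wu}; see also Austin \cite{Aus}. Zooming in on a slice of $X\times Y$ then moves the logarithm of its slope by an irrational rotation, and all three proofs use the equidistribution of this rotation. As soon as $Y$ has two independent ratios, the rotation becomes a multi-rotation, whose orbits can be very thin \cite{FX,Hoc24}. Progress has therefore depended on the following Diophantine condition: for some $C$ and infinitely many $N$,
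\begin{equation}\label{eq:dioph}
\Big|\sum_i m_i\log|\alpha_i|-\sum_jn_j\log|\beta_j|\Big|\ge N^{-C}
\quad\text{for integers }0\le m_i,n_j\le N\text{, not all zero.}
\end{equation}
Under this condition, Algom, Hochman and Wu \cite{AHW} ruled out affine embeddings of $X$ in a strongly separated $Y$, and recently Shmerkin and Usuki \cite{SU} proved \eqref{eq:furst}. By Baker's theorem, this covers independent ratios when those of \emph{both} sets are algebraic. However, Hochman's examples \cite{Hoc24} show that \eqref{eq:dioph} can fail for independent ratios, even if $X$ is the middle-third Cantor set and $Y$ is generated by two maps. In those examples the slopes seen along a positive-density set of times have dimension zero, so projection theorems give no information about them.

In this paper we remove the Diophantine condition, and with it every assumption on $Y$. We require only the following of $X$.

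\begin{description}
\item[Condition (A):] Either the $|\alpha_i|$ are integer powers of a single real number, or the $\alpha_i$ are all algebraic.
\end{description}
Every homogeneous $X$ satisfies Condition (A). The translations are unrestricted.

\begin{thm}\label{thm:main}
Conjecture \ref{conj} holds whenever $X$ satisfies Condition (A). Moreover, \eqref{eq:furst} then holds for every $C^1$ diffeomorphism $g$ of $\R$, with Assouad dimension on the left.
\end{thm}

In view of the construction above, this gives an exact criterion for small sets.

\begin{cor}\label{cor:iff}
Suppose that $X$ satisfies Condition (A) and $\dim X+\dim Y\le1$. Then $\dim(g(X)\cap Y)=0$ for all $C^1$ diffeomorphisms $g$ if and only if $X$ and $Y$ do not resonate.
\end{cor}

In Furstenberg's original problem, one of the two invariant sets can now be replaced by any self-similar set.

\begin{cor}\label{cor:xm}
Let $m\ge2$ be an integer and let $A\subseteq[0,1]$ be closed and invariant under multiplication by $m$ modulo one. If no non-empty product of $|\beta_j|$'s is an integer power of $m$, then \eqref{eq:furst} holds with $A$ in place of $X$, for every $C^1$ diffeomorphism $g$.
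\end{cor}

The embedding conjecture of Feng, Huang and Rao \cite{FHR}, in the form studied in \cite{AHW}, reduces to homogeneous $X$. It is thus also a consequence.

\begin{cor}\label{cor:emb}
Let $X$ be arbitrary and $\dim Y<1$. If $g(X)\subseteq Y$ for a $C^1$ diffeomorphism $g$, then $\log|\alpha_i|\in\spn_\Q\{\log|\beta_j|\}_{j\in J}$ for all $i$.
\end{cor}

Theorem \ref{thm:main} is deduced from a statement about measures, which was proved under \eqref{eq:dioph} in \cite{SU}. Let $\cD_n$ be the partition of $\R$ into dyadic intervals of length $2^{-n}$. For $q>1$ write
\[
D_q(\mu)=\lim_{n\to\infty}\frac{-\log\sum_{D\in\cD_n}\mu(D)^q}{(q-1)n}.
\]
All logarithms are to base $2$.

\begin{thm}\label{thm:Lq}
Suppose that $X$ satisfies Condition (A) and does not resonate with $Y$. Let $\mu,\nu$ be self-similar measures for the two families, and let $\lambda_{a,b}$ be the image of $\mu\times\nu$ under $(x,y)\mapsto ax+by$. Then for all $q>1$ and $a,b\neq0$,
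\[
D_q(\lambda_{a,b})=\min\{1,D_q(\mu)+D_q(\nu)\},
\]
and the limit on the left is uniform for $a,b$ in compact subsets of $\R\setminus\{0\}$.
\end{thm}

We do not prove Conjecture \ref{conj} in full. It remains open when \eqref{eq:dioph} fails and neither set satisfies Condition (A). That condition enters only in Proposition \ref{prop:gap}, which concerns the ratios of $X$ alone. Extending that proposition to all ratios would complete the conjecture.

Here is an outline of the proof. A counterexample yields a stationary way of choosing the digits of points $x\in X$ and $y\in Y$ such that $z=ax+by$ has dimension smaller than $1$ and smaller than the entropy of the digits. By Hochman's inverse theorem, after revealing some information we can make $z$ almost zero-dimensional while the digits keep positive entropy. Thus $ax$ and $-by$ become nearly interchangeable.

The main new idea is to contradict this by comparing heights. Take $K$ widely spaced blocks of digits, and rescale them by products of the $\beta_j^{\pm1}$ so that their $y$-parts fall into one set of numbers of small height. The sum of the $y$-parts then carries little entropy. By non-resonance, the same rescaling gives the $x$-parts very different heights, so their sum remembers all $K$ blocks. For transcendental ratios the numbers of small height are too numerous for this to be useful directly. We compensate by combining many independent copies with random coefficients. The outcome is an expansion that involves only the ratios of $X$, and has large entropy but arbitrarily small dimension. We show that this is impossible by adapting a sumset argument from the recent solution of the exact overlaps conjecture \cite{OAI}; see also \cite{KK}.

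Section \ref{sec:prelim} sets up the stationary framework and states the main technical result, Theorem \ref{thm:technical}. Sections \ref{sec:null}, \ref{sec:gap} and \ref{sec:heights} are independent of each other and supply its three ingredients. They are combined in Section \ref{sec:proof}. The results stated above are derived in Section \ref{sec:remaining}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a word $u$ over $I$, write $\varphi_u(x)=\alpha_ux+\sigma_u$ for the corresponding composition. Define $\psi_v,\beta_v,\tau_v$ likewise. By the open set condition, an interval of length $r$ contains $\sigma_u$ for only $O(1)$ words $u$ with $|\alpha_u|\asymp r$, and the same holds for $Y$.

We write $H$ for Shannon entropy, $\MI$ for mutual information, and $\cD_n(Z)$ for the cell of $\cD_n$ containing $Z$. We use without comment that if one variable determines another up to $O(1)$ possibilities, then the conditional entropy is $O(1)$. In particular, translations, bounded dilations and perturbations of size $O(2^{-n})$ change the entropy of $\cD_n(Z)$ by $O(1)$.

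\subsection{Stationary expansions}

A \emph{system} $(T,\cR,W,L)$ consists of an invertible measure-preserving map $T$ of a standard probability space, a $T$-invariant $\sigma$-algebra $\cR$, a finite-valued process $W_p=W_0\circ T^p$, and an integer $L\geq1$. A \emph{digit} is a bounded real function $\xi$ that is measurable for $\cR\vee\sigma(W_0)$. We write
\[
W[p,p')=(W_r)_{p\le r<p'},\qquad
\xi[p,p')=\sum_{p\le r<p'}2^{-Lr}\,\xi\circ T^r,\qquad
\cell Zp=\cD_{Lp}(Z),
\]
and $\cF_p=\cR\vee\sigma(W_r:r<p)$. Implicit constants may depend on the system and the digit, but not on time parameters.

An \emph{environment} is a $\sigma$-algebra $\cS\supseteq\cR$ that is invariant under some positive power of $T$. Define
\[
h(W|\cS)=\lim_{n\to\infty}\frac{H(W[0,n)\,|\,\cS)}{Ln},\qquad
d(\xi|\cS)=\lim_{n\to\infty}\frac{H(\cell{\xi[0,n)}n\,|\,\cS)}{Ln}.
\]
We need two standard facts on relative entropy; see for example \cite{Gla}. If $\cS$ is $T^n$-invariant, then
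\begin{equation}\label{eq:past}
H\big(W[0,n)\,\big|\,\cS\vee\cF_0\big)=Ln\,h(W|\cS).
\end{equation}
If in addition $Q$ is finite-valued and $\cQ=\sigma(Q\circ T^{kn}:k\in\Z)$, then by the addition formula
\begin{equation}\label{eq:addition}
h(W|\cS\vee\cQ)\ge h(W|\cS)-\frac{H(Q|\cS)}{Ln}.
\end{equation}
Note that \eqref{eq:past} gives $\MI(W[0,n);\cF_0\,|\,\cR)=o(n)$.

Let us check that $d(\xi|\cS)$ exists. Passing to a power of $T$, we may take $\cS=\cR$. Let $\mu_0$ be the conditional law of $\xi[0,\infty)$ given $\cF_0$, and put
\[
\mu_p=\mu_0\circ T^p,\qquad g_n=\frac1{Ln}H(\mu_0,\cD_{Ln}).
\]
For $p\geq 0$, the law of $\xi[0,\infty)$ given $\cF_p$ is a translate of $\mu_p$ scaled by $2^{-Lp}$. By concavity,
\begin{equation}\label{eq:super}
H(\mu_0,\cD_{L(p+l)}|\cD_{Lp})\ge Ll\,\E(g_l\circ T^p|\cF_0)-O(1).
\end{equation}
So $n\E g_n$ is superadditive up to a constant, and $\E g_n$ converges. Since conditioning on $\cF_0$ instead of $\cR$ costs $o(n)$, the limit is $d(\xi|\cR)$.

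Clearly $d(\xi|\cR)\le\min\{1,h(W|\cR)\}$. If $\cR$ and $W$ generate the whole $\sigma$-algebra, then invariant sets belong to $\cF_0$ modulo null sets. In that case \eqref{eq:past} and $\E g_n\to d(\xi|\cR)$ show that $h(W|\cR)$ and $d(\xi|\cR)$ are the averages of their values over the ergodic components.

\subsection{Models of $X\times Y$}

\begin{defn}\label{def:model}
A \emph{model} is an ergodic system $(T,\cR,W,L)$ of the following form. Each $W_p=(u_p,v_p)$ is a pair of non-empty words over $I$ and $J$ respectively. There are random variables $a_0,b_0$, bounded away from $0$ and $\infty$ in absolute value, such that $a_p=2^{-Lp}a_0\circ T^p$ and $b_p=2^{-Lp}b_0\circ T^p$ satisfy
\[
a_{p+1}=a_p\alpha_{u_p},\qquad b_{p+1}=b_p\beta_{v_p}.
\]
Finally, $\cR=\sigma(a_p,b_p:p\in\Z)$.
\end{defn}

A model carries three digits,
\[
x=a_0\sigma_{u_0},\qquad y=b_0\tau_{v_0},\qquad z=x+y.
\]
Observe that $x[p,p')=a_p\sigma_{u_p\cdots u_{p'-1}}$, and similarly for $y$. Also, $\cR$ determines how a concatenation $u_p\cdots u_{p'-1}$ is cut into its pieces. The open set condition therefore gives:
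\begin{equation}\label{eq:osc}
\parbox{0.82\textwidth}{Given $\cR$, any two of $\cell{x[0,n)}n$, $\cell{y[0,n)}n$, $\cell{z[0,n)}n$ determine $W[0,n)$ up to $O(1)$ possibilities.}
\end{equation}

\begin{thm}\label{thm:technical}
If $X$ satisfies Condition (A) and does not resonate with $Y$, then in every model
\[
d(z|\cR)=\min\{1,h(W|\cR)\}.
\]
\end{thm}

\subsection{The inverse theorem}

The following is \cite[Theorem 2.7]{Hoc14}, with its conclusion averaged over the components of each level.

\begin{thm}[Hochman]\label{thm:inverse}
For $\varepsilon>0$ and an integer $l\geq1$ there is $\delta>0$ such that the following holds for all large $m$. Let $\mu,\nu$ be probability measures on $[0,1]$ with $H(\mu*\nu,\cD_m)<H(\mu,\cD_m)+\delta m$. Then all but $\varepsilon m$ of the levels $1\le k\le m$ satisfy
\[
H(\mu,\cD_{k+l}|\cD_k)\ge(1-2\varepsilon)l\qquad\text{or}\qquad H(\nu,\cD_{k+l}|\cD_k)\le2\varepsilon l.
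\]
\end{thm}

Let $U_m(\mu)$ be the number of levels $1\le k\le m$ satisfying the first alternative. For large $m$ we obtain, for \emph{all} $\mu,\nu$,
\begin{equation}\label{eq:inverse}
H(\nu,\cD_m)\le U_m(\mu)+4\varepsilon m+\delta^{-1}\big(H(\mu*\nu,\cD_m)-H(\mu,\cD_m)\big).
\end{equation}
Indeed, this is trivial if the bracket is at least $\delta m$. Otherwise, apply the theorem, using that the bracket is at least $-O(1)$ and that $H(\nu,\cD_m)=\frac1l\sum_{k\le m}H(\nu,\cD_{k+l}|\cD_k)+O(l)$. After a dyadic rescaling, the same argument applies to measures on any fixed bounded interval.

\section{Conditioning the dimension away}\label{sec:null}

For a digit $\xi$, let $\cQ_n(\xi)$ be the $\sigma$-algebra generated by
\[
\cell{\xi[kn,(k+1)n)}{(k+1)n},\qquad k\in\Z.
\]
It records each block of $n$ digits up to the scale at which the block ends. By \eqref{eq:addition}, revealing it lowers $h$ by at most $d(\xi|\cR)+o(1)$. We show that if $d(\xi|\cR)<1$, then the unrecorded parts of the blocks contribute almost nothing. This is a version of \cite[Theorem 1.3]{Hoc14} for dependent digits.

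\begin{prop}\label{prop:null}
Suppose that $T$ has finitely many ergodic components, and that $d(\xi|\cR)<1$ on each of them. Then $d(\xi\,|\,\cR\vee\cQ_n(\xi))\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Revealing the component changes all entropies by $O(1)$, so we may assume that $T$ is ergodic. Write $d=d(\xi|\cR)$ and fix $0<\varepsilon<(1-d)/4$.

\emph{Step 1: $\mu_0$ is rarely close to uniform.} For an integer $l$ put
\[
\Delta_p=\frac1{Ll}H(\mu_0,\cD_{L(p+l)}|\cD_{Lp}).
\]
By \eqref{eq:super} and by telescoping,
\[
\Delta_p\ge\E(g_l\circ T^p|\cF_0)-O(1/l),\qquad \frac1m\sum_{p<m}\Delta_p=g_m+O(l/m).
\]
Apply the ergodic theorem as $m\to\infty$, and then let $l\to\infty$. This gives $\E(d-g_m)^+\to0$. As $\E g_m\to d$, it follows that $g_m\to d$ in $L^1$.

The first relation now shows that $\E(d-\Delta_p)^+\to0$ as $l\to\infty$, uniformly in $p$. By the second, $\limsup_m\frac1m\sum_{p<m}\E|\Delta_p-d|$ tends to $0$ as $l\to\infty$. For $Lp\le k<L(p+1)$ we have $H(\mu_0,\cD_{k+Ll}|\cD_k)\le Ll\Delta_p+L$. So by Markov's inequality we can fix $l$ such that
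\begin{equation}\label{eq:porous}
\E\,U_{Lm}(\mu_0)\le\varepsilon Lm\qquad\text{for all large }m,
\end{equation}
where $U$ is defined with the parameters $\varepsilon$ and $Ll$. Let $\delta$ be the corresponding constant in \eqref{eq:inverse}.

\emph{Step 2: the past is almost invisible at future scales.} Put $f(n)=H(\cell{\xi[0,n)}n|\cR)$, and $Z=\xi[-s,0)$ for $s\ge0$. We claim that, uniformly in $s$,
\begin{equation}\label{eq:leak}
H\big(\cell Zn\,\big|\,\cell Z0,\cR\big)\le6\varepsilon Ln+\delta^{-1}\big(f(s+n)-f(s)-Lnd\big)+o(n).
\end{equation}

Fix a large $m$. For $t\ge0$ let $\cG_t=\cR\vee\sigma(W[0,t),\cell Zt)$, and let $\nu_t$ be the conditional law of the fractional part of $2^{Lt}Z$ given $\cG_t$. Let $\pi_t$ and $\pi'_t$ be the conditional laws of $W[t,t+m)$ given $\cF_t$ and given $\cR\vee\sigma(W[0,t))$ respectively. By stationarity and martingale convergence, $\E\|\pi_t-\pi'_t\|\to0$ as $t\to\infty$, where the norm is total variation.

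Now $Z$ is $\cF_t$-measurable, $\cG_t\subseteq\cF_t$, and $\pi'_t$ is $\cG_t$-measurable. Hence the conditional law of $(Z,W[t,t+m))$ given $\cG_t$ is, on average, within $2\E\|\pi_t-\pi'_t\|$ of $\operatorname{Law}(Z|\cG_t)\times\pi_t$. Given $\cG_t$, the cell $\cell{\xi[-s,t+m)}{t+m}$ has $O(2^{Lm})$ possible values. By uniform continuity of entropy, as $t\to\infty$ and uniformly in $s$,
\begin{align*}
\E H(\mu_t*\nu_t,\cD_{Lm})&\le H\big(\cell{\xi[-s,t+m)}{t+m}\,\big|\,\cG_t\big)+O(1)+o(1)\\
&\le f(s+t+m)-f(s+t)+O(1)+o(1).
\end{align*}
The second line holds because $\cG_t$ determines $\cell{\xi[-s,t+m)}t$ up to $O(1)$ possibilities. The terms $O(1)$ do not depend on $m$.

Apply \eqref{eq:inverse} to $\mu_t,\nu_t$ at level $Lm$, take expectations, and use \eqref{eq:porous} and $\E g_m\to d$. If $m$ was chosen large enough, we get
\[
H\big(\cell Z{t+m}\,\big|\,\cG_t\big)\le6\varepsilon Lm+\delta^{-1}\big(f(s+t+m)-f(s+t)-Lmd\big)+o(1).
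\]
Sum over the multiples $t$ of $m$ in $[0,n)$. This proves \eqref{eq:leak} with the left side conditioned also on $W[0,n)$. Removing that conditioning costs at most $\MI(W[0,n);\cF_0|\cR)=o(n)$.

\emph{Step 3: conclusion.} Given $\cQ_n(\xi)$, the cell $\cell{\xi[0,kn)}{(k+1)n}$ determines $\cell{\xi[0,(k+1)n)}{(k+1)n}$ up to $O(1)$ possibilities. By the chain rule,
\begin{multline*}
H\big(\cell{\xi[0,Nn)}{Nn}\,\big|\,\cR\vee\cQ_n(\xi)\big)\\
\le\sum_{k<N}\Big(H\big(\cell{\xi[0,kn)}{(k+1)n}\,\big|\,\cell{\xi[0,kn)}{kn},\cR\big)+O(1)\Big).
\end{multline*}
By stationarity, the $k$-th entropy on the right is the left side of \eqref{eq:leak} with $s=kn$. The terms containing $\delta^{-1}$ telescope to $\delta^{-1}(f(Nn)-LNnd)$. Dividing by $LNn$ and letting $N\to\infty$, we obtain $d(\xi|\cR\vee\cQ_n(\xi))\le6\varepsilon+o(1)$.
\end{proof}

\section{Positive entropy forces positive dimension}\label{sec:gap}

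Call a digit $\xi$ an \emph{$X$-digit} if there is an $\cR$-measurable $a_0$, bounded away from $0$ and $\infty$ in absolute value, with the following two properties. First, $\xi/a_0$ takes finitely many real values. Second, writing $a_p=2^{-Lp}a_0\circ T^p$, the ratio $a_1/a_0$ takes finitely many values, each a product of $\alpha_i$'s.

\begin{prop}\label{prop:gap}
Assume Condition (A). For every $X$-digit $\xi$ there is $c>0$ such that, for every environment $\cS$,
\[
\liminf_{n\to\infty}\frac1nH(\xi[0,n)\,|\,\cS)>1\quad\Longrightarrow\quad d(\xi|\cS)\ge c.
\]
\end{prop}

The entropy in the hypothesis is that of the exact value of $\xi[0,n)$, and it may be located at arbitrarily small scales. It is essential that $c$ does not depend on $\cS$.

\subsection{Thinly spread entropy adds up}

Let $A$ be a real random variable that takes boundedly many values given a $\sigma$-algebra $\cS$, and let $\nu$ be its conditional law. As in \cite{Var}, we average entropy over translations of the grid. For $s\in\R$ put
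\begin{align*}
F(s)&=\int_0^1H(\lfloor2^sA+t\rfloor\,|\,\cS)\,dt\\
&=-\E\int_0^1\log\nu\big([A-2^{-s}t,\,A+2^{-s}(1-t))\big)\,dt.
\end{align*}
We call $F$ the \emph{profile} of $(A,\cS)$. The second expression shows that it is non-decreasing and tends to $H(A|\cS)$.

The next lemma is a variant of the finite-law pair bound of \cite{OAI}. It is proved by the same strategy, which is to recover the summands from their sum along random nested partitions.

\begin{lem}\label{lem:thin}
For every integer $K\ge2$ there is $\delta>0$ with the following property. Suppose that $F(s+1)-F(s)\le\delta$ for all integers $s\ge0$, and let $(A_k,\cS_k)_{k\le K}$ be independent copies of $(A,\cS)$. Then
\[
H(A_1+\dots+A_K\,|\,\cS_1\vee\dots\vee\cS_K)\ge\tfrac K2H(A|\cS)-KF(0).
\]
\end{lem}

\begin{proof}
Let $t$ be uniform on $[0,1)$ and independent of $(A,\cS)$. Put $B=A+t$ and $\mathcal B_s=\cS\vee\sigma(t,\cD_s(B))$. Let $\pi_s$ be the conditional law of $\cD_{s+1}(B)$ given $\mathcal B_s$, and set
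\[
\iota_s=-\log\pi_s(\cD_{s+1}(B)),\qquad e_s=\E\iota_s=F(s+1)-F(s).
\]
Let $N_s$ be the event that $B$ is within $2^{-s-10}$ of the midpoint of $\cD_s(B)$. We first show that
\begin{equation}\label{eq:nearcut}
\sum_{s\ge0}\E(\iota_s1_{N_s})\le\tfrac1{10}H(A|\cS).
\end{equation}

Fix $\nu$ and the value $A=a$, so that only $t$ is random. Let $\phi_s=-\log\nu(\cD_s(a+t)-t)$. Then $\iota_s=\phi_{s+1}-\phi_s$, and $\phi_s$ increases to $\phi=-\log\nu(\{a\})$. Fix $0<\lambda<\phi$. Let $r>0$ be minimal with $\nu([a-r,a+r])\ge2^{-\lambda}$, and let $s^*$ be the largest integer with $2^{-s^*}\ge r$.

Suppose that $\phi_s\le\lambda<\phi_{s+1}$. The first inequality forces $s\le s^*$, and the second forces $a+t$ to lie within $r$ of $2^{-s-1}\Z$. The probability that this happens for some $0\le s<s^*-10$ is at most $2r\cdot2^{s^*-10}\le2^{-9}$. For each of the at most eleven remaining $s$, the event $N_s$ has probability $2^{-9}$. Therefore
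\[
\sum_{s\ge0}\PP(\phi_s\le\lambda<\phi_{s+1},\,N_s)\le12\cdot2^{-9}<\tfrac1{10}.
\]
Integrating over $\lambda\in(0,\phi)$, and then over $(\nu,a)$, gives \eqref{eq:nearcut}.

Now take $K$ independent copies of this construction. Let $S=B_1+\dots+B_K$, and let $\cG_s$ be the join of the $K$ copies of $\mathcal B_s$. By the chain rule and symmetry,
\begin{equation}\label{eq:decode}
\begin{split}
K\big(H(A|\cS)-F(0)\big)&=H(B_1,\dots,B_K|\cG_0)\\
&\le H(S|\cG_0)+K\sum_{s\ge0}H(\cD_{s+1}(B_1)\,|\,\cG_s,S).
\end{split}
\end{equation}
It suffices to bound the last sum by $\frac12H(A|\cS)$. Below, $\pi_s,\iota_s,N_s$ refer to the first copy.

Choose $m$ with $K2^{-m}\le2^{-12}$, and fix $s$. For $k\ge2$, select a cell of $\cD_{s+m}$ that is most likely to contain $B_k$ given the $k$-th copy of $\mathcal B_s$, and let $b_k$ be its left endpoint. Let $M_s$ be the event that some $B_k$ with $k\geq 2$ misses its selected cell, and let $q_s=\PP(M_s|\cG_s)$. Both are independent of the first copy. A probability vector with largest entry $1-q$ has entropy at least $q$, and also at least $q\log(1/q)$. Hence
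\begin{equation}\label{eq:qs}
\max\{\E q_s,\ \E(q_s\log(1/q_s))\}\le K(e_s+\dots+e_{s+m-1})\le Km\delta.
\end{equation}

Put $\widehat B=S-\sum_{k\ge2}b_k$. Outside $M_s$ we have $|\widehat B-B_1|\le2^{-s-12}$. Given a small $\eta>0$, define a probability vector $\pi'$ on the two halves of $\cD_s(B_1)$ as follows. If $q_s\le\eta$ and $\widehat B$ is farther than $2^{-s-11}$ from the midpoint, let $\pi'$ be $\frac1{10}\pi_s$ plus mass $\frac9{10}$ on the half lying on the side of $\widehat B$. Otherwise let $\pi'=\pi_s$. Write $\iota'=-\log\pi'(\cD_{s+1}(B_1))$. Then:
\begin{itemize}
\item if $q_s\le\eta$ and neither $M_s$ nor $N_s$ occurs, the extra mass is placed on the correct half, so $\iota'\le\iota_s/10$ by concavity of the logarithm;
\item if $q_s>\eta$, or if $M_s$ does not occur, then $\iota'\le\iota_s$;
\item in all cases $\iota'\le\iota_s+4$.
\end{itemize}
Since $\pi'$ is determined by $\cG_s$ and $S$, Gibbs' inequality gives
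\begin{align*}
H(\cD_{s+1}(B_1)|\cG_s,S)\le\E\iota'
&\le\big(\tfrac1{10}+\E q_s+\PP(q_s>\eta)\big)e_s\\
&\qquad+\E(\iota_s1_{N_s})+4\E(q_s1_{\{q_s\le\eta\}}).
\end{align*}
Choose $\eta$ with $\log(1/\eta)\ge40Km$, and put $\delta=\eta/(10Km)$. By \eqref{eq:qs}, the coefficient of $e_s$ is at most $\frac3{10}$, and the last terms sum over $s$ to at most $\frac1{10}H(A|\cS)$. Together with \eqref{eq:nearcut}, this bounds the sum in \eqref{eq:decode} by $\frac12H(A|\cS)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

Let $n$ be large, with $\cS$ invariant under $T^n$, and put $A=\xi[0,n)/a_0$. Then $H(A|\cS)\ge n$. Let $F$ be the profile of $(A,\cS)$. Since $A$ is bounded, $F(0)=O(1)$.

\emph{Step 1: a definite share of the entropy lies in one window of scales.} Fix a product $\alpha$ of $\alpha_i$'s with $\ell=\log(1/|\alpha|)\ge1$. Let $r$ be uniform on $\{0,\dots,n-1\}$ and independent of everything else. The pair $(\alpha^rA,\cS\vee\sigma(r))$ has profile $F'(s)=\frac1n\sum_{r<n}F(s-r\ell)$. By monotonicity of $F$,
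\begin{equation}\label{eq:smear}
F'(s+1)-F'(s)\le\tfrac1n\big(F(s+1)-F(s+1-n\ell)\big).
\end{equation}

A sum of $K$ copies of $\alpha^rA$ is a sum of $Kn$ terms $\alpha_ue$, where $u$ has length $O(n)$ and $e$ is one of the finitely many values of $\xi/a_0$. We claim that there are at most $(2K)^{Cn}$ such sums, with $C$ independent of $K$ and $n$. If the $|\alpha_i|$ are powers of one number, there are only $O(n)$ possible terms, and the claim follows by counting multisets. If the $\alpha_i$ are algebraic, fix a basis of the number field that they generate. The coefficient of each $e$ has coordinates of size at most $Kn2^{O(n)}$, with a common denominator $2^{O(n)}$ depending only on $n$, and the claim follows again. This is the only use of Condition (A) in the paper.

Fix $K$ with $K/2>C\log(2K)+1$, and let $\delta$ be given by Lemma \ref{lem:thin}. For large $n$ the conclusion of that lemma fails for $\alpha^rA$. By \eqref{eq:smear}, $F$ must therefore increase by more than $\delta n$ on some interval of length $n\ell$. Such an interval is covered by at most $\ell+2$ of the intervals $[Lnj,Ln(j+1)]$, and those with $j<0$ contribute $O(1)$. So for large $n$ there is an integer $j\ge0$ such that
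\begin{equation}\label{eq:window}
H\big(\cell{\xi[0,n)}{(j+1)n}\,\big|\,\cell{\xi[0,n)}{jn},\cS\big)\ge c'n,\qquad c'=\frac{\delta}{2(\ell+2)}.
\end{equation}
We have no bound on $j$, but $c'$ does not depend on $n$ or $\cS$.

\emph{Step 2: consecutive blocks fill consecutive windows.} In this step all entropies are conditioned on $\cS$. For $0\le k<N$ put
\begin{gather*}
V_k=W[kn,(k+1)n),\qquad B_k=\xi[kn,(k+1)n),\\
C_k=\cell{B_k}{(k+j)n},\qquad C'_k=\cell{B_k}{(k+j+1)n}.
\end{gather*}
Let $\mathbf C=(C_k)_{k<N}$ and $\zeta=\cell{\xi[0,Nn)}{(N+j)n}$. Subtracting the other blocks from $\xi[0,Nn)$, we see that $\zeta$, $\mathbf C$ and $V_{<k}$ determine $C'_k$ up to $O(1)$ possibilities. Therefore
\[
H(\zeta)\ge\sum_k\MI(\zeta;V_k|\mathbf C,V_{<k})\ge\sum_kH(C'_k|\mathbf C,V_{<k})-O(N).
\]
Since $C_k$ and $C_k'$ are functions of $V_k$,
\begin{align*}
\sum_k\big(H(C'_k|C_k)-H(C'_k|\mathbf C,V_{<k})\big)
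&\le\sum_k\big(H(V_k|C_k)-H(V_k|\mathbf C,V_{<k})\big)\\
&=\sum_kH(V_k)-H(V_{<N})-\Big(\sum_kH(C_k)-H(\mathbf C)\Big)\\
&\le N\big(H(V_0)-Ln\,h(W|\cS)\big)=N\cdot o(n).
\end{align*}
By \eqref{eq:window} and stationarity, $H(C'_k|C_k)\ge c'n$. So for one fixed large $n$ we have $H(\zeta)\ge c'Nn/2$ for all $N$. Finally, $H(\zeta)$ exceeds $H(\cell{\xi[0,Nn)}{Nn})$ by at most $Ljn$. Letting $N\to\infty$ gives $d(\xi|\cS)\ge c'/(2L)$. \qed

\section{Heights}\label{sec:heights}

In this section both families are arbitrary. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. Let $\cP_n\subseteq\R$ be the set of values, at the numbers $\alpha_i^{\pm1},\beta_j^{\pm1},\sigma_i,\tau_j$, of integer polynomials of degree at most $n$ and length at most $2^n$. These sets are symmetric and increasing, $\cP_n\cP_m\subseteq\cP_{n+m}$, and a sum of at most $2^m$ elements of $\cP_n$ lies in $\cP_{n+m}$. Counting integers and counting polynomials gives
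\begin{equation}\label{eq:growth}
n\le\log|\cP_n|\le (n+1)^{O(1)}\qquad(n\geq1).
\end{equation}

Let $\mathbb K$ be the field generated by the parameters. Choose a transcendence basis $t=(t_1,\dots,t_s)$, possibly empty, and a basis $e_1=1,e_2,\dots,e_r$ of $\mathbb K$ over $\Q(t)$. Let $M_f$ be the matrix of multiplication by $f\in\mathbb K$. Let $\Delta\in\Z[t]\setminus\{0\}$ be a common denominator for the matrices of $\alpha_i^{\pm1},\beta_j^{\pm1},\sigma_i,\tau_j$. Then:
\begin{equation}\label{eq:matrix}
\parbox{0.82\textwidth}{For $f\in\cP_n$, the entries of $\Delta^nM_f$ lie in $\Z[t]$ and have degree $O(n)$ and length $2^{O(n)}$.}
\end{equation}

\subsection{Heights grow linearly in every direction}

Let $\Gamma\le\R^\times$ be the group generated by the $\alpha_i$ and $\beta_j$. Write $\bar g$ for the image of $g\in\Gamma$ in the finite-dimensional vector space $\Gamma\otimes_\Z\R$. These images form a lattice, and $\bar g=0$ only for $g=\pm1$. Fix a norm on this space, scaled so that $\|\bar g\|\le n$ implies $g\in\cP_n$.

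The following converse is in the spirit of Northcott's theorem over finitely generated fields \cite{Mor}. We give a direct proof.

\begin{lem}\label{lem:height}
There is $C_*$ such that if $g\in\Gamma$ is a quotient of two elements of $\cP_n$, then $\|\bar g\|\le C_*n$.
\end{lem}

\begin{proof}
Let $\lambda(g)$ be the least such $n$. The function $\lambda$ is subadditive on $\Gamma$ and invariant under inversion. So $\lambda_\infty(g)=\lim_m\lambda(g^m)/m\le\lambda(g)$ extends to a seminorm on $\Gamma\otimes\R$, and it suffices to show that this seminorm is a norm. If it were not, its open unit ball would contain infinitely many lattice points, by Minkowski's theorem. We show that there are only finitely many.

Suppose $\lambda_\infty(g)<1$. Then $g^m=f/f'$ for some $m\ge1$ and $f,f'\in\cP_m$. Let $\chi\in\Z[t][Z]$ be a $\Q(t)$-multiple of $\det(Z-M_g)$ that is primitive over $\Z[t]$, and put
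\[
\chi_m(Z)=\prod_{\omega^m=1}\chi(\omega Z)=\operatorname{Res}_S\big(S^m-1,\chi(SZ)\big)\in\Z[t][Z].
\]
This polynomial is also primitive. Indeed, modulo a prime of $\Z[t]$, it is the product of the non-zero polynomials $\chi(\omega Z)$ as $\omega$ runs over the roots of $S^m-1$ in an extension field, counted with multiplicity.

Moreover, $\chi_m$ is a $\Q(t)$-multiple of $\det(Z^m-M_g^m)$, and hence of
\[
G=\Delta^{rm}\det(Z^mM_{f'}-M_f)\in\Z[t][Z]\setminus\{0\}.
\]
By Gauss's lemma, $\chi_m$ divides $G$ in $\Z[t][Z]$. The Mahler measure $\mathsf M$ in the variables $(t,Z)$ is multiplicative, is at least $1$ on non-zero integer polynomials, and is at most the length. So \eqref{eq:matrix} gives
\[
m\deg_t\chi\le\deg_tG=O(m),\qquad\mathsf M(\chi)^m=\mathsf M(\chi_m)\le\mathsf M(G)\le2^{O(m)}.
\]
Thus $\chi$ has bounded degree and bounded Mahler measure, and so it belongs to a fixed finite set. Since $g$ is a root of $\chi$, there are finitely many possibilities for $g$.
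\end{proof}

\subsection{Widely spaced blocks do not interfere}

\begin{lem}\label{lem:spacing}
There is $C^*$ with the following property. Let $n\geq1$ and $f_0,\dots,f_N\in\cP_n$, and let each of $g_1,\dots,g_N$ be a product of at least $C^*n$ of the $\alpha_i$. If $\sum_{k=0}^Ng_1\cdots g_kf_k=0$, then all the $f_k$ vanish.
\end{lem}

\begin{proof}
A non-zero element of $\cP_n$ can be extremely small, so we let the parameters vary. Apply the implicit function theorem to the minimal polynomial of a primitive element of $\mathbb K$ over $\Q(t)$. This gives a ring homomorphism $f\mapsto\tilde f$ from $\mathbb K$ to holomorphic germs at the point $t\in\mathbb C^s$, which sends the $t_i$ to the coordinate functions and satisfies $\tilde f(t)=f$.

Take a small closed polydisc centered at $t$ on which the germs of $\alpha_i^{\pm1},\beta_j^{\pm1},\sigma_i,\tau_j$ and $e_1,\dots,e_r$ are defined, and on which $|\tilde\alpha_i|\le\vartheta<1$ for all $i$. If $s=0$, this polydisc is a point. Let $\|f\|_\infty$ be the maximum of $|\tilde f|$ on it. We claim that
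\[
2^{-O(n)}\le\|f\|_\infty\le2^{O(n)}\qquad\text{for }f\in\cP_n\setminus\{0\}.
\]
The upper bound is clear. For the lower bound, let $G=\det(\Delta^nM_f)$, a non-zero integer polynomial in $t$ of degree $O(n)$. Its coefficients of top total degree are among its Taylor coefficients at $t$, so $\|G\|_\infty\ge2^{-O(n)}$ by Cauchy's estimates. By Cramer's rule, $G=\Delta^nf\sum_ic_ie_i$, where the $c_i$ are cofactors of $\Delta^nM_f$. Hence \eqref{eq:matrix} gives $\|G\|_\infty\le2^{O(n)}\|f\|_\infty$, which proves the claim.

If $f_0\ne0$, the assumed relation gives $2^{-O(n)}\le2^{O(n)}\sum_{k\ge1}\vartheta^{C^*nk}$. This is false when $C^*$ is large. So $f_0=0$, and we divide by $g_1$ and repeat.
\end{proof}

\section{Proof of Theorem \ref{thm:technical}}\label{sec:proof}

Fix a model and write $h=h(W|\cR)$ and $d=d(z|\cR)$. Suppose, for a contradiction, that
\[
d<1\qquad\text{and}\qquad\gamma:=L(h-d)>0.
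\]
We construct an $X$-digit that violates Proposition \ref{prop:gap}. The construction depends on a large integer $n$. The constants $C_0,\dots,C_3,K,M$ below are independent of $n$, and $o(\cdot)$ refers to $n\to\infty$.

\subsection{The two drifts are different}

Let $\mathbf a=\E\,\overline{\alpha_{u_0}}$ and $\mathbf b=\E\,\overline{\beta_{v_0}}$, which are vectors in $\Gamma\otimes\R$. The next lemma is the only place where non-resonance is used.

\begin{lem}\label{lem:drift}
$\mathbf a\ne\mathbf b$.
\end{lem}

\begin{proof}
Let $m_i$ be the expected number of occurrences of $i$ in $u_0$, and define $n_j$ similarly from $v_0$. If only one $m_i$ were non-zero, then $x$ would be $\cR$-measurable, and \eqref{eq:osc} would give $d=h$. So at least two $m_i$ are non-zero, and likewise at least two $n_j$.

The equation $\mathbf a=\mathbf b$ reads $\sum m_i\bar\alpha_i=\sum n_j\bar\beta_j$. In a lattice basis, this is a homogeneous linear system with integer coefficients. If it held, it would have a non-negative integer solution with the same support, and this is a resonance.
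\end{proof}

\subsection{Choice of multipliers}

Choose an integer $C_0\ge1$ such that, for every $n$, all values of $x[p,p+n)/a_p$ and $y[p,p+n)/b_p$ lie in a set $\Lambda_n\subseteq\cP_{C_0n}$ with $|\Lambda_n|\le2^{C_0n}$.

\begin{lem}\label{lem:hash}
There is $C_1$ such that for infinitely many $n$ we can find an integer $1\le R\le n^{O(1)}$ and $\theta_1,\dots,\theta_R\in\cP_{3C_0n}$ with the following properties.
\begin{enumerate}
\item The map $(\lambda_i)\mapsto\sum_i\theta_i\lambda_i$ is injective on $\Lambda_n^R$.
\item $\log|\cP_{6C_0n}|\le C_1Rn$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R=\lfloor\log|\cP_{3C_0n}|/(3C_0n)\rfloor$, which has the required size by \eqref{eq:growth}. Choose the $\theta_i$ independently and uniformly from $\cP_{3C_0n}$. Two distinct tuples have the same image with probability at most $1/|\cP_{3C_0n}|\le2^{-3C_0nR}$, and there are at most $2^{2C_0nR}$ pairs. So some choice satisfies (1). By \eqref{eq:growth}, the ratio $\log|\cP_{6C_0n}|/\log|\cP_{3C_0n}|$ is bounded along an infinite set of $n$, and this gives (2).
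\end{proof}

From now on $n$ is as in the lemma. Fix an integer $K$ with $K\gamma>C_1+1$, and a large integer $M$. For $1\le k\le K$ let $n_k=M^kn$, and choose $\kappa_k\in\Gamma$ with $\|\bar\kappa_k+n_k\mathbf b\|=O(1)$. Define random elements of $\Gamma$ by
\[
g_k=\kappa_k\,a_{n_k}/a_0,\qquad g'_k=\kappa_k\,b_{n_k}/b_0.
\]
Let $E\in\cR$ be the event that
\[
\|\bar g_k-n_k(\mathbf a-\mathbf b)\|\le n\quad\text{and}\quad\|\bar g'_k\|\le n\qquad\text{for all }k\le K.
\]
By the ergodic theorem, $\PP(E)=1-o(1)$. The next lemma says that the same multipliers compress the blocks of $y$ and separate the blocks of $x$.

\begin{lem}\label{lem:twosides}
If $M$ is large enough, there is an integer $C_2$ such that the following hold on $E$ for large $n$, where $(\lambda_{k,i})$ ranges over $\Lambda_n^{KR}$.
\begin{enumerate}
\item The sum $\sum_{k,i}g'_k\theta_i\lambda_{k,i}$ lies in $\cP_{6C_0n}$.
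\item The sum $\sum_{k,i}g_k\theta_i\lambda_{k,i}$ lies in $\cP_{C_2n}$, and it is an injective function of $(\lambda_{k,i})$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=\|\mathbf a-\mathbf b\|>0$. On $E$ we have $g'_k\in\cP_n$ and
\[
(M^kv-1)n\le\|\bar g_k\|\le(M^kv+1)n.
\]
Both membership statements follow, since $KR\le n^{O(1)}$.

Suppose two distinct tuples give the same sum in (2). Subtracting, we get $\sum_kg_kf_k=0$ with $f_k\in\cP_{5C_0n}$. By Lemma \ref{lem:hash}, the $f_k$ are not all zero. If $k$ is the last index with $f_k\ne0$, then
\[
g_k=-\frac1{f_k}\sum_{l<k}g_lf_l
\]
is a quotient of two elements of $\cP_{n'}$, for some $n'\le(M^{k-1}v+5C_0+2)n$. Lemma \ref{lem:height} gives $M^kv-1\le C_*(M^{k-1}v+5C_0+2)$. For large $M$ this is false for every $k\ge1$.
\end{proof}

Fix such an $M$. Let $P=C_3n$, where $C_3$ is an integer larger than $M^K+1$, larger than $C^*(C_2+1)$, and larger than the logarithm of the number of values of $W_0$.

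\subsection{The selected blocks of $z$ have small dimension}

Let $\cR_1=\cR\vee\cQ_n(z)$, which is $T^n$-invariant. By Proposition \ref{prop:null}, $d(z|\cR_1)=o(1)$. The generating cell $\cell{z[0,n)}n$ is a function of $W[0,n)$ given $\cR$, and its entropy given $\cR$ is $Lnd+o(n)$. So \eqref{eq:addition} and the chain rule give
\begin{equation}\label{eq:hidden}
\gamma n-o(n)\le Ln\,h(W|\cR_1)\le H(W[0,n)|\cR_1)\le\gamma n+o(n).
\end{equation}

Consider the system $(T^P,\cR_1,W[0,P),LP)$, and in it the digits
\[
x^k=1_E\,x[n_k,n_k+n),\qquad y^k=1_E\,y[n_k,n_k+n),\qquad z^k=x^k+y^k.
\]
For these digits, the notations $[\cdot,\cdot)$, $d$ and $\cQ_m$ refer to this system.

\begin{lem}\label{lem:restrict}
For each $k$ we have $d(z^k|\cR_1)=o(1)$. For fixed $n$, we have $d(z^k|\cR_1\vee\cQ_m(z^k))\to0$ as $m\to\infty$.
\end{lem}

\begin{proof}
Let $V_j=W[jn,(j+1)n)$ for $0\le j<C_3N$. The number $z^k[0,N)$ is the sum of $z[jn,(j+1)n)$ over an $\cR$-measurable set $S$ of these indices. By \eqref{eq:hidden},
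\[
\MI(V_S;V_{S^c}|\cR_1)\le\sum_jH(V_j|\cR_1)-H(W[0,NP)|\cR_1)\le C_3N\cdot o(n).
\]
Given $\cR_1$ and $V_{S^c}$, the numbers $z^k[0,N)$ and $z[0,NP)$ differ by a known constant. Hence
\[
H\big(\cD_{LNP}(z^k[0,N))\,\big|\,\cR_1\big)\le H\big(\cD_{LNP}(z[0,NP))\,\big|\,\cR_1\big)+C_3N\cdot o(n)+O(1).
\]
Dividing by $LNP$ and letting $N\to\infty$ gives the first statement.

The map $T^P$ has finitely many ergodic components. Given $\cR_1$, the digit $z^k$ is a function of $n$ of the symbols $W_p$. By the choice of $C_3$, its dimension is therefore less than $1$ on every component. So Proposition \ref{prop:null} gives the second statement.
\end{proof}

\subsection{The contradiction}

Take $KR$ copies of the system $(T^P,\cR_1,W[0,P),LP)$, indexed by $(k,i)$, and join them relatively independently over $\cR_1$. The result is again a system, with transformation $\widehat T$, invariant $\sigma$-algebra $\cR_1$ and scale parameter $LP$. All copies share the variables $a_p,b_p$ and the event $E$. Write $x^{k,i},y^{k,i},z^{k,i}$ for the digits $x^k,y^k,z^k$ of the copy $(k,i)$, and put
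\[
\hat x=\sum_{k,i}\kappa_k\theta_i\,x^{k,i},\qquad\hat y=\sum_{k,i}\kappa_k\theta_i\,y^{k,i}.
\]
Let $\lambda_{k,i}=x^{k,i}/a_{n_k}$, which lies in $\Lambda_n$ on $E$ and is zero off $E$. Write $\boldsymbol\lambda=(\lambda_{k,i})_{k,i}$. Then
\[
\hat x/a_0=\sum_{k,i}g_k\theta_i\lambda_{k,i}\in\cP_{C_2n}.
\]
The ratio $a_P/a_0$ takes finitely many values, each a product of at least $P$ of the $\alpha_i$. So $\hat x$ is an $X$-digit. Differences of values of $\hat x/a_0$ lie in $\cP_{(C_2+1)n}$, and $P\ge C^*(C_2+1)n$. Hence Lemma \ref{lem:spacing} and Lemma \ref{lem:twosides}(2) show that
\begin{equation}\label{eq:recover}
\text{given }\cR,\text{ the number }\hat x[0,N)\text{ determines }(\boldsymbol\lambda\circ\widehat T^r)_{0\le r<N}.
\end{equation}

We estimate the entropy of $\boldsymbol\lambda$, in bits per step of $\widehat T$. Given $\cR_1$, the copies are independent, so their contributions add. The contribution of the copy $(k,i)$ is at least $H(x^k|\cR_1\vee\cF_{n_k})$, with $\cF_{n_k}$ as in the original model. Since $n$ divides $n_k$, the $\sigma$-algebra $\cR_1$ records the cell of $z[n_k,n_k+n)$. By \eqref{eq:osc}, \eqref{eq:past} and \eqref{eq:hidden},
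\begin{align*}
H(x^k|\cR_1\vee\cF_{n_k})&\ge H\big(W[n_k,n_k+n)\,\big|\,\cR_1\vee\cF_{n_k}\big)-O(1)-\PP(E^c)C_0n\\
&\ge\gamma n-o(n).
\end{align*}
So $\boldsymbol\lambda$ has entropy at least $KR(\gamma n-o(n))$ per step, given $\cR_1$.

For $m\ge1$ define the environment
\[
\cS_m=\cR_1\vee\sigma(\hat y\circ\widehat T^r:r\in\Z)\vee\bigvee_{k,i}\cQ_m(z^{k,i}).
\]
We bound the cost of the extra conditioning by \eqref{eq:addition}. By Lemma \ref{lem:twosides}(1), $\hat y/b_0\in\cP_{6C_0n}$, so by Lemma \ref{lem:hash} revealing $\hat y$ costs at most $C_1Rn$ per step. Revealing $\cQ_m(z^{k,i})$ costs at most a quantity that tends to $LP\,d(z^k|\cR_1)$ as $m\to\infty$, and this limit is $o(n)$ by Lemma \ref{lem:restrict}. Thus, for $m$ large in terms of $n$, the entropy of $\boldsymbol\lambda$ per step given $\cS_m$ is at least
\[
Rn\,(K\gamma-C_1-o(1)).
\]
Fix $n$ so large that this exceeds $2$. By \eqref{eq:recover} and Proposition \ref{prop:gap}, there is $c>0$ such that $d(\hat x|\cS_m)\ge c$ for all large $m$.

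On the other hand, $\hat x=\sum_{k,i}\kappa_k\theta_iz^{k,i}-\hat y$. The coefficients $\kappa_k\theta_i$ are now fixed real numbers, and $\hat y[0,N)$ is $\cS_m$-measurable. So by Lemma \ref{lem:restrict},
\[
d(\hat x|\cS_m)\le R\sum_{k}d\big(z^k\,\big|\,\cR_1\vee\cQ_m(z^k)\big)\longrightarrow0\qquad(m\to\infty).
\]
This contradiction proves Theorem \ref{thm:technical}. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:Lq}, and of the corollaries}\label{sec:remaining}

\subsection{Proof of Theorem \ref{thm:Lq}}

Let $(\mathsf p_i)$ and $(\mathsf p'_j)$ be the weights of $\mu$ and $\nu$. Extend them multiplicatively to words, and put $\mathsf p(u,v)=\mathsf p_u\mathsf p'_v$. Words of weight zero are ignored. Under the open set condition it is classical that $(q-1)D_q(\mu)$ is the solution $t_\mu$ of $\sum_i\mathsf p_i^q|\alpha_i|^{-t_\mu}=1$, and similarly for $\nu$. Put $t=t_\mu+t_\nu$.

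By scaling, it suffices to treat $c\le|a|,|b|\le1$, where $0<c<\min_{i,j}\{|\alpha_i|,|\beta_j|\}$ is fixed. Every dyadic square of level $n$ is mapped into $O(1)$ cells of $\cD_n$, so
\[
\sum_{D\in\cD_n}\lambda_{a,b}(D)^q\gtrsim\sum_{D\in\cD_n}\mu(D)^q\sum_{D\in\cD_n}\nu(D)^q.
\]
By H\"older's inequality the left side is also $\gtrsim2^{-(q-1)n}$. It remains to show that
\begin{equation}\label{eq:goal}
\Theta:=\limsup_{n\to\infty}\frac1n\log\sup_{a,b}\sum_{D\in\cD_n}\lambda_{a,b}(D)^q\le-\min\{q-1,t\}.
\end{equation}
We pass to a stationary process by averaging over scales, as Furstenberg did in \cite{Fur70}. Before that we fix the contraction ratios of long blocks, a device from \cite{GSSY}.

\emph{Fixing the ratios.} Take $L$ large, with $2^{-L}<c$. The limsup in \eqref{eq:goal} is attained along a sequence $n=LN$, with $a,b$ depending on $N$. Cut each infinite word over $I$ into words $u_0,u_1,\dots$, ending $u_p$ as soon as $|a\alpha_{u_0\cdots u_p}|\le2^{-L(p+1)}$. These words are non-empty and have length $O(L)$. The numbers $a_p=a\alpha_{u_0\cdots u_{p-1}}$ satisfy $c\le2^{Lp}|a_p|\le1$. Define $v_p$ and $b_p$ in the same way.

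A sequence $w=(u_p,v_p)_{p<N}$ specifies a cylinder of mass $\mathsf p(w)=\prod_p\mathsf p(u_p,v_p)$. On this cylinder, $ax+by$ is within $O(2^{-LN})$ of the cell
\[
D(w)=\cD_{LN}(a\sigma_{u_0\cdots u_{N-1}}+b\tau_{v_0\cdots v_{N-1}}).
\]
The sequence $(a_p,b_p)_{p\le N}$ has at most $2^{\varepsilon_LLN}$ possible values, where $\varepsilon_L=O(\log L/L)$. Restrict to one of these values, and let $m(D)$ be the total mass of the remaining $w$ with $D(w)=D$. By Minkowski's inequality, the value can be chosen so that
\[
S:=\sum_Dm(D)^q\ge2^{LN(\Theta-q\varepsilon_L-o(1))}.
\]
Pick one of the remaining $w$ at random, with probability $\mathsf p(w)\,m(D(w))^{q-1}/S$. Then $H(w|D(w))=\E\log\big(m(D(w))/\mathsf p(w)\big)$, and consequently
\begin{equation}\label{eq:variational}
\log S=H(w)+(q-1)H(w|D(w))+q\,\E\log\mathsf p(w).
\end{equation}

\emph{Passing to the limit.} Extend the sequence $(2^{Lp}a_p,2^{Lp}b_p,u_p,v_p)_{p<N}$ to a two-sided one in some fixed way, and shift it by an independent uniform $k\in\{0,\dots,N-1\}$. Along a subsequence, the resulting laws converge weakly to a shift-invariant measure $\PP$. This measure has all the properties in Definition \ref{def:model}, except possibly ergodicity. For it put
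\[
h=h(W|\cR),\qquad d=d(z|\cR),\qquad \chi=\tfrac1L\E\log\mathsf p(W_0).
\]
Then $\E\log\mathsf p(w)/(LN)\to\chi$. We claim that
\begin{equation}\label{eq:usc}
\limsup_N\frac{H(w)}{LN}\le h,\qquad\limsup_N\frac{H(w|D(w))}{LN}\le h-d.
\end{equation}

Fix $n$. Let $\mathcal A\subseteq\cR$ be a finite partition that depends on finitely many coordinates and whose atoms have $\PP$-null boundary. Take it fine enough that $(a_0,b_0)$ varies by at most $2^{-Ln}$ on each atom. Let $\zeta$ be the cell $\cell{z[0,n)}n$, computed with $(a_0,b_0)$ replaced by a fixed representative from the atom. Then $\zeta$ is a function of $(\mathcal A,W[0,n))$, and it is within $O(1)$ cells of $\cell{z[0,n)}n$.

By the chain rule,
\[
H(w|D(w))\le\frac1n\sum_{k\le N-n}H\big(w[k,k+n)\,\big|\,D(w),w[0,k)\big)+O_{L,n}(1).
\]
For the sequence shifted by $k$, the atom of $\mathcal A$ is determined by $k$. The value of $\zeta$ is determined up to $O(1)$ possibilities by $k$, $D(w)$ and $w[0,k)$. Forgetting $k$ only increases conditional entropy, and the law of $(\mathcal A,W[0,n))$ converges as $N\to\infty$. Therefore
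\[
\limsup_N\frac nNH(w|D(w))\le H_\PP\big(W[0,n)\,\big|\,\mathcal A,\cell{z[0,n)}n\big)+O(1),
\]
with $O(1)$ independent of $n$ and $\mathcal A$. Let $\mathcal A$ increase to $\cR$, divide by $Ln$, and let $n\to\infty$. This gives the second inequality in \eqref{eq:usc}. The first follows in the same way, omitting $D(w)$ and $\zeta$.

\emph{Conclusion.} By \eqref{eq:variational} and \eqref{eq:usc},
\[
\Theta-q\varepsilon_L\le h+(q-1)(h-d)+q\chi.
\]
The right side is an average over ergodic components, so the same inequality holds in some model.

In that model, $\cR$ prescribes the ratios of the words $u=u_0\cdots u_{n-1}$ and $v=v_0\cdots v_{n-1}$, and both are $\asymp2^{-Ln}$ in absolute value. Among words with a given ratio, none is a proper prefix of another. So the possible pairs $(u,v)$ satisfy
\[
\sum\mathsf p(u,v)\le1,\qquad\sum\mathsf p(u,v)^q=O(2^{-Lnt}).
\]
By Jensen's inequality, $h+\chi\le0$ and $h+q\chi\le-t$.

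By Theorem \ref{thm:technical}, either $d=h$ or $d=1$. In the first case $\Theta-q\varepsilon_L\le h+q\chi\le-t$. In the second, $\Theta-q\varepsilon_L\le q(h+\chi)-(q-1)\le-(q-1)$. Letting $L\to\infty$ proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The passage from $L^q$ bounds to slices follows \cite{Shm}. Let $s=\dim X+\dim Y$ and $s'=\max\{0,s-1\}$, and fix $\varepsilon>0$. Let $\mu,\nu$ be the self-similar measures with weights $|\alpha_i|^{\dim X}$ and $|\beta_j|^{\dim Y}$. They are Ahlfors regular, and $D_q(\mu)+D_q(\nu)=s$ for every $q$. By Theorem \ref{thm:Lq} with large $q$, every interval of length $r$ has $\lambda_{a,b}$-mass $O(r^{\min\{1,s\}-\varepsilon})$, uniformly for $a,b$ in a compact subset of $\R\setminus\{0\}$.

Suppose that $x_1,\dots,x_N\in X$ are $r$-separated, and that $|ax_k+by_k-t|\le r$ for some $t\in\R$ and $y_k\in Y$. The open squares of side $r$ centered at the points $(x_k,y_k)$ are disjoint and have $\mu\times\nu$-mass $\gtrsim r^s$. They are all mapped into one interval of length $O(r)$. Hence
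\begin{equation}\label{eq:tube}
N=O(r^{-s'-\varepsilon}).
\end{equation}

Let $g$ be a $C^1$ diffeomorphism and $Z=X\cap g^{-1}(Y)$. Given $0<r<1$, there is $R_0$ such that for $R\le R_0$ and $x_0\in Z$, the map $g$ is within $rR$ of its tangent at $x_0$ on the ball $B=B(x_0,R)$. The sets $X\cap B$ and $Y\cap g(B)$ are covered by $O(1)$ cylinders $\varphi_u(X)$ and $\psi_v(Y)$ with $|\alpha_u|,|\beta_v|\asymp R$. If $\varphi_u(x)\in B$ and $g(\varphi_u(x))=\psi_v(y)$, then
\[
\Big|\frac{g'(x_0)\alpha_u}R\,x-\frac{\beta_v}R\,y-t\Big|\le r,
\]
where $t$ depends only on $x_0,R,u,v$. By \eqref{eq:tube}, $Z\cap B$ is covered by $Cr^{-s'-\varepsilon}$ balls of radius $rR$ centered in $Z$, where $C$ is independent of $r$, $R$ and $x_0$. Fix $r$ with $C\le r^{-\varepsilon}$ and iterate. This shows that $Z$, and hence $g(Z)=g(X)\cap Y$, has Assouad dimension at most $s'+2\varepsilon$. \qed

\subsection{Proof of the corollaries}

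Corollary \ref{cor:iff} follows from Theorem \ref{thm:main} and the construction preceding Conjecture \ref{conj}.

For Corollary \ref{cor:xm} we may assume that $A$ is infinite. Let $X_N$ be generated by the increasing similarities that map $[0,1]$ onto those closed $m$-adic intervals of level $N$ in $[0,1]$ that meet $A$. Then $A\subseteq X_N$, and $\dim X_N\to\dim A$ because the box and Hausdorff dimensions of $A$ agree \cite{Fur67}. Each $X_N$ is homogeneous and does not resonate with $Y$. Apply Theorem \ref{thm:main} to $X_N$ and let $N\to\infty$.

For Corollary \ref{cor:emb} we use the reduction in \cite[Section 6]{AHW}. Fix $i\in I$ and distinct $i_1,i_2\in I$. For large $N$, the words $i_1i_2i^N$ and $i_2i_1i^N$ generate a strongly separated homogeneous set $X'\subseteq X$ of positive dimension. Since $g(X')\subseteq Y$ and $\dim Y<1$, the bound \eqref{eq:furst} fails for $X'$. So $X'$ resonates with $Y$, and therefore
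\[
\log|\alpha_{i_1}\alpha_{i_2}|+N\log|\alpha_i|\in\spn_\Q\{\log|\beta_j|\}_{j\in J}.
\]
Subtracting these relations for two consecutive values of $N$ completes the proof. \qed

\end{document}
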